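\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\ep}{\epsilon}
\newcommand{\Op}{O_\prec}

\title[The exponent $2/3$ in the BKS midpoint problem]{The exponent $2/3$ in the BKS midpoint problem in almost every direction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Give the edges of $\ZZ^2$ independent passage times, drawn from one absolutely continuous law with an exponential moment. With no assumption on the limit shape, we prove that a geodesic of length $n$ visits the midpoint of its endpoints with probability at most $n^{-2/3+o(1)}$, in almost every direction and also on average over directions. This is the conjectured exponent in the Benjamini--Kalai--Schramm midpoint problem. In every direction the probability is at most $n^{-1/2+o(1)}$.

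These bounds come from a description of the coalescence scale which is valid in all directions. Up to a factor $n^{o(1)}$, it is the distance $w$ at which the transversal second difference of the time constant equals $\sqrt w$. Parallel geodesics starting closer than $w$ meet, and those starting farther apart do not.

The proof rests on moving one of two competing growth clusters, together with its environment, relative to the other.
\end{abstract}

\maketitle

\section{Introduction}

Random edge lengths turn a graph into a random metric space. First-passage percolation, which goes back to Hammersley--Welsh~\cite{HW}, asks what this space and its shortest paths look like at large scales. Surveys may be found in~\cite{Ke86,ADH}.

Let $(t_e)$ be independent non-negative weights on the edges of $\ZZ^2$, with common distribution $G$. The passage time $T(\pi)$ of a path $\pi$ is the sum of its weights, and $T(u,v)$ is the least passage time of a path from $u$ to $v$. Under the assumptions below this minimum is almost surely attained by exactly one path, the geodesic $\gamma(u,v)$.

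\subsection{Results}
Our only assumptions, in force throughout the paper, are
\begin{gather}
\EE\, e^{\alpha t_e}<\infty\quad\text{for some }\alpha>0,\tag{EXP}\label{EXP}\\
G\text{ has a density}.\tag{ABS}\label{ABS}
\end{gather}
The time constant $\mu(v):=\lim_k T(0,\lfloor kv\rfloor)/k$ is then a norm on $\RR^2$ with the symmetries of the lattice, and its unit ball is the limit shape~\cite{CD,Ke86}. We set
\[
m(\theta):=\mu(1,\theta).
\]
By symmetry it is enough to consider the directions $(1,\theta)$ with $|\theta|\le1$. We say that $\theta$ has \emph{finite curvature} if
\begin{equation}\label{eq:curv}
m(\theta+t)+m(\theta-t)-2m(\theta)\le Ct^2\qquad\text{for some $C$ and all }t.
\end{equation}
Since $m$ is convex and Lipschitz, almost every $\theta$ has finite curvature. We call $\theta$ \emph{curved} if, in addition, the left-hand side is at least $ct^2$ for $|t|\le1$, with $c>0$. We use the $\ell_1$ norm $\|\cdot\|$ and write $\Lambda_r:=[-r,r]^2\cap\ZZ^2$.

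\subsubsection{The midpoint problem}
Let $p(n,h)$ be the probability that the geodesic from $0$ to $(n,h)$ passes within distance $1$ of $(n/2,h/2)$. Benjamini--Kalai--Schramm~\cite{BKS} asked whether it tends to zero. Dembin--Elboim--Peled~\cite{DEP} proved the bound $n^{-1/16+o(1)}$ when the limit shape has more than $40$ extreme points, and noted that the true exponent should be $2/3$. Our main result reaches this exponent.

\begin{thm}\label{thm:mid}
Suppose $G$ satisfies \eqref{EXP} and \eqref{ABS}, and let $\ep>0$.
\begin{enumerate}
\item For every $\theta\in[-1,1]$ of finite curvature, and hence for almost every $\theta$, there is $C_\theta>0$ such that
\[
p(n,\lfloor\theta n\rfloor)\le C_\theta\, n^{-2/3+\ep}\qquad\text{for all }n\ge1.
\]
\item There is $C>0$ such that for all $n\ge1$,
\[
\frac1n\sum_{|h|\le n}p(n,h)\le Cn^{-2/3+\ep}\qquad\text{and}\qquad\max_{|h|\le n}p(n,h)\le Cn^{-1/2+\ep}.
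\]
\end{enumerate}
\end{thm}

All three bounds follow from a single estimate. For $v\in\RR^2$ and $x\ge0$ put
\[
\Psi(v,x):=\mu(v+xe_2)+\mu(v-xe_2)-2\mu(v).
\]
The ratio $\Psi(v,x)/x$ is non-decreasing in $x$ and has a finite positive limit. There is therefore a unique $w(v)>0$ with
\begin{equation}\label{eq:wdef}
\Psi(v,w(v))=\sqrt{w(v)}.
\end{equation}
This length is deterministic and depends only on the limit shape. For $v=(n,\theta n)$ it is at least of order $n^{2/3}$ when $\theta$ has finite curvature, and of exactly this order when $\theta$ is curved.

\begin{thm}\label{thm:general}
Suppose $G$ satisfies \eqref{EXP} and \eqref{ABS}. There is $\theta_1>1$ such that the following holds for the cone $\cC:=\{(a,b)\in\ZZ^2:a\ge1,\ |b|\le\theta_1a\}$. For each $\ep>0$ there are $C,c>0$ such that $w(v)\ge c\|v\|^{1/2-\ep}$ for all $v\in\cC$, and
\[
\PP\big(z\in\gamma(u,v)\big)\le C\|v-u\|^{\ep}\Big(\frac1{w(z-u)}+\frac1{w(v-z)}\Big)\qquad\text{whenever }z-u,\ v-z\in\cC .
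\]
\end{thm}

\subsubsection{Coalescence of geodesics}
The same length governs the merging of nearby geodesics.

\begin{thm}\label{thm:coal}
Suppose $G$ satisfies \eqref{EXP} and \eqref{ABS}. Let $\ep>0$ and $0<\delta\le1/4$. There is $C>0$ such that for all $r\ge1$ and $v=(n,h)\in\ZZ^2$ with $n\ge1$ and $|h|\le n$:
\begin{enumerate}
\item With probability at least $1-Cn^\ep r/w(v)$, all geodesics from $\Lambda_r$ to $v+\Lambda_r$ pass through a common vertex.
\item With probability at least $1-Crn^{-1/2+\delta+\ep}$, every two of these geodesics differ in at most $n^{1-\delta}$ edges. If $h=\lfloor\theta n\rfloor$ with $\theta$ curved, this holds with probability at least $1-C_\theta rn^{-2/3+2\delta+\ep}$.
\end{enumerate}
\end{thm}

In particular, in almost every direction, geodesics whose endpoints are $n^{2/3-\ep}$ apart meet with high probability. The corresponding result of~\cite{DEP} allows endpoints $n^{1/8-\ep}$ apart, under a limit shape assumption.

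\subsubsection{Fluctuations and sharpness}
Our last theorem shows that the scale $w$ cannot be improved in any direction.

\begin{thm}\label{thm:fluct}
Suppose $G$ satisfies \eqref{EXP} and \eqref{ABS}, and let $\ep,b>0$. The following hold for all large $n$ and all $v=(n,h)\in\ZZ^2$ with $|h|\le n$, where $w=w(v)$.
\begin{enumerate}
\item With probability at least $1-n^{-b}$, we have $|T(0,v)-\mu(v)|\le n^\ep\sqrt w$ and $\gamma(0,v)$ stays within distance $n^\ep w$ of the segment $[0,v]$.
\item We have $\EE\, T(0,v)-\mu(v)\ge n^{-\ep}\sqrt w$. With probability at least $1-n^{-\ep/2}$, every vertex of $\gamma(0,v)$ with first coordinate $\lfloor n/2\rfloor$ is at distance at least $n^{-\ep}w$ from $[0,v]$, provided that $\ep\le1/4$.
\end{enumerate}
\end{thm}

Thus parallel geodesics at distance much larger than $n^\ep w$ are disjoint, and some vertex of the middle column is visited with probability at least $n^{-2\ep}/w$. In curved directions this probability is $n^{-2/3-o(1)}$. Moreover, for every $n$ there is an $h$ with $w(n,h)\le Cn^{2/3}$ (Lemma~\ref{lem:sum}). So for no $G$ can a bound for all directions and all vertices of the middle column have an exponent larger than $2/3$.

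\subsection{Disjoint geodesics}
Theorems~\ref{thm:general} and~\ref{thm:coal} are deduced from the following technical statement. By \emph{column} $k$ we mean $\{k\}\times\ZZ$, and by the \emph{slab} $[j,k]$ we mean $\{j,\dots,k\}\times\ZZ$. A \emph{slab geodesic} is a fastest path between its endpoints among the paths contained in the slab.

\begin{prop}[Disjoint geodesics]\label{prop:disjoint}
Let $0<\delta<1/10$ and $b>0$. Let $v=(n,h)\in\cC$ with $n$ large, and put $x:=n^{-\delta}w(v)$. With probability at least $1-n^{-b}$, every family of pairwise vertex-disjoint geodesics of the slab $[0,n]$ from $\{0\}\times[0,x]$ to $\{n\}\times[h,h+x]$ has at most $n^{8\delta}$ members.
\end{prop}

\subsection{Overview of the proofs}
The heuristic derivation of the exponent $2/3$~\cite{HHF} assumes that the passage times to a distant target from two points at distance $x$ differ by about $\sqrt x$. Equation~\eqref{eq:wdef} balances this gain against the deterministic cost of changing direction. We prove the diffusive behavior, from above and from below, by one operation.

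Grow two competing clusters from the two points. As the weights are revealed, copy those of the first cluster to a new lattice unchanged, and copy those of the second cluster with a vertical shift. Fill the remaining edges independently. The new environment is again IID, and the distance between the two sources has changed.

If the clusters are \emph{pushed together}, some weights are lost along their interface. We arrange that the first cluster loses nothing. The better of the two passage times then deteriorates by at most a polylogarithmic amount, and only when the two are nearly tied. This is a discrete heat inequality for the law of their difference, and it gives the upper bound $\sqrt x$. If the clusters are \emph{pulled apart}, planarity shows that the winning path survives, while the fresh edges in the gap improve on it when the two times are nearly tied. This gives the reverse inequality.

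A bootstrap argument turns the upper bound into concentration of passage times on the scale $\sqrt w$. The lower bound implies that the mean passage time exceeds the time constant by about $\sqrt w$. Now cut a slab into $M$ blocks. A path which is typical in every block exceeds the time constant by about $\sqrt{Mw}$ or more, and so is not a geodesic. Every geodesic is therefore unusually fast in some block, and the van den Berg--Kesten inequality shows that few disjoint paths can be so. This proves Proposition~\ref{prop:disjoint}. The theorems follow by averaging over vertical translates.

\subsection{Discussion and open problems}

\subsubsection{The midpoint problem and coalescence}
That $p(n,h)\to0$ was proved by Damron--Hanson~\cite{DH} under a differentiability assumption and by Ahlberg--Hoffman~\cite{AH} in general, in both cases without a rate. The first rate for explicit distributions is that of~\cite{DEP}. Alexander~\cite{Al23} obtained precise exponents under unverified hypotheses on curvature and fluctuations. For exponential last-passage percolation, which is exactly solvable, the exponent $2/3$ was obtained by Basu--Hoffman--Sly~\cite{BHS}.

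\subsubsection{Recent work}
OpenAI~\cite{OA1,OA2} has announced that there are no bigeodesics in the plane, that the limit shape is strictly convex for exponential weights, and that it is differentiable for Gamma weights. The last result makes the bounds of~\cite{DEP} unconditional for those weights. Differentiability for the corner growth model is treated in~\cite{JRS}. We need differentiability for all $G$ satisfying \eqref{EXP} and \eqref{ABS}, and derive it in Lemma~\ref{lem:corner}.

According to~\cite[Section 1]{Gr}, preliminary preprints of Armstrong and of Bou-Rabee, Yang and Zhang from December 2026 report convergence to the directed landscape for planar first- and last-passage percolation under model-specific assumptions on the weights. We know these works only through that account, and our fluctuation estimates may overlap with theirs for the models they treat. Our theorems cover every $G$ satisfying \eqref{EXP} and \eqref{ABS}, and the midpoint bound concerns an event at the lattice scale, whose probability a scaling limit alone does not determine. None of the works in this subsection is used below.

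\subsubsection{Origins of the ideas}
Bounding the number of disjoint geodesics by the van den Berg--Kesten inequality, and deducing a midpoint estimate, is the strategy of~\cite{BHS}, where the inputs come from exact formulas. From~\cite{DEP} we take the trapping of geodesics, the averaging over translates and a perturbation lemma. Lemma~\ref{lem:corner} is a version of the fluctuation bound of Wehr--Aizenman~\cite{WA} and Newman--Piza~\cite{NP}, and the passage from concentration to confinement also follows~\cite{NP}. The competing clusters are those of H\"aggstr\"om--Pemantle~\cite{HP}. Pulling them apart resembles Liggett's coupling showing that a more spread-out one-dimensional contact process survives better~\cite[Chapter VI]{Li}.

\subsubsection{What remains open}
We do not obtain the exponent $2/3$ in any prescribed direction, such as the axis, nor a matching lower bound in almost every direction. Both depend on the size of $w$, and so on the curvature of the limit shape, which we do not determine. It would also be interesting to remove the factors $n^\ep$.

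\subsection{Reader's guide}
Section~\ref{sec:upper} fixes conventions and proves the diffusive upper bound. Section~\ref{sec:geometry} derives from it the concentration of passage times and the geometry of geodesics. Section~\ref{sec:disjoint} proves the diffusive lower bound and Proposition~\ref{prop:disjoint}. The four theorems are deduced in Section~\ref{sec:main}.

\section{The diffusive upper bound}\label{sec:upper}

\subsection{Conventions and basic lemmas}
Throughout, $N$ is a large parameter. All vertices and lengths over which we quantify are bounded by $N^A$, where $A$ is fixed but arbitrary. Constants $C,c>0$ may depend on $G$ and on the fixed parameters.

An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(N^{-b})$ for every $b$, uniformly in the parameters. We intersect polynomially many such events without comment, so our estimates also apply at random vertices. We write $X\prec Y$, or $X=\Op(Y)$, if for every $\ep>0$ we have $|X|\le N^\ep Y$ w.o.p. The same notation is used for deterministic quantities. The passage times below have moments bounded by powers of $N$, so exceptional events contribute $O(N^{-b})$ to expectations.

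\begin{lem}\label{lem:basic}
Let $\ep>0$. The following hold w.o.p.\ for all $u$ with $\|u\|\le N^A$.
\begin{enumerate}
\item The edges at $u$ have weight at most $\log^2N$.
\item Every self-avoiding path from $u$ with $k\ge\log^2N$ edges has passage time at least $ck$.
\item $|T(u,v)-\mu(v-u)|\le(N+\|v-u\|)^\ep\|v-u\|^{1/2}$ for all $v\in\ZZ^2$.
\end{enumerate}
\end{lem}

\begin{proof}
The first item follows from \eqref{EXP}, and the second from \cite[Proposition 5.8]{Ke86}. The third follows from the first when $\|v-u\|\le N^\ep$. Otherwise it follows from the bounds $\PP(|T(0,v)-\EE T(0,v)|\ge t\|v\|^{1/2})\le Ce^{-ct}$ for $t\le c\|v\|$, due to Kesten~\cite{Ke93}, and $|\EE T(0,v)-\mu(v)|\le C\|v\|^{1/2}\log\|v\|$, due to Alexander~\cite{Al97}.
\end{proof}

Let $\mu_0:=\mu(e_1)$. Convexity and symmetry give $\mu(t,y)\ge\mu_0\max\{|t|,|y|\}$. For $|s|<\mu_0$ put
\[
H(s):=\min_{\theta\in\RR}\,\{m(\theta)-s\theta\}.
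\]
This function is positive and concave, and $\mu(t,y)-sy\ge|t|H(s)$ for all $t,y$. The tilt $s$ will always satisfy $|s|\le s_0$ for some fixed $s_0<\mu_0$. Every statement is claimed for every $s_0$, so we may enlarge $s_0$ in the course of a proof.

For $\ell\in\ZZ$ define the tilted point-to-line passage time
\[
F^s_\ell(v):=\min_{y\in\ZZ}\,\{T(v,v+(\ell,y))-sy\}.
\]
Its law depends only on $s$ and $|\ell|$. By Lemma~\ref{lem:basic}, the optimal path has polynomial length w.o.p., and
\begin{equation}\label{eq:crude}
F^s_\ell(v)-|\ell|H(s)\prec\sqrt{|\ell|+1}.
\end{equation}

We build new environments by the following procedure. Edges are examined one at a time, each chosen as a function of the weights seen so far. \emph{Before} its weight is seen, and as a function of the same information, an edge may be given a \emph{destination}, which is an edge not previously used as one. In the new environment $t^*$, each destination carries the weight of the edge sent to it. All other edges, called \emph{fresh}, receive new independent weights with law $G$.

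\begin{lem}\label{lem:copy}
The environment $t^*$ is IID with law $G$.
\end{lem}

\begin{proof}
Take bounded functions $\varphi_e$ for finitely many edges $e$. After $k$ steps, form the product over these $e$ of $\varphi_e(t_e^*)$ if $e$ has been filled, and of $\int\varphi_e\,dG$ otherwise. This is a bounded martingale in $k$. Letting $k\to\infty$ gives $\EE\prod_e\varphi_e(t^*_e)=\prod_e\int\varphi_e\,dG$.
\end{proof}

The order of examination comes from a \emph{two-source exploration}. Given sources $u_1,u_2$ and starting times $a_1,a_2\in\RR$, let $\tau_i(v):=a_i+T(u_i,v)$ and $\tau:=\min\{\tau_1,\tau_2\}$. A vertex has type~$1$ if $\tau_1\le\tau_2$ there, and type~$2$ otherwise. If $v$ has type $i$, then so does every vertex of $\gamma(u_i,v)$. We \emph{settle} the vertices in increasing order of $\tau$, as in Dijkstra's algorithm, and on settling a vertex we examine its edges which have not yet been examined. At that moment its type and its value of $\tau$ are known. Each edge of $\gamma(u_i,v)$, for $v$ of type $i$, is examined at its earlier endpoint.

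\subsection{Pushing two clusters together}

\begin{prop}\label{prop:upper}
For integers $\ell,x\ge1$ and $|s|\le s_0$, we have $F^s_\ell(0)-F^s_\ell(xe_2)\prec\sqrt x$.
\end{prop}

\begin{proof}
Write $F=F^s_\ell$ and $B_x:=F(0)-F(xe_2)$. Put $L:=\log^2N$, $R:=\log^3N$ and $J:=2RL$. We show that for $x\ge0$, $0\le a\le N^{A+1}$ and every $b$,
\begin{equation}\label{eq:heat}
\EE(B_{x+1}-a)_+\le\EE(B_x-a)_++J\,\PP(0\le B_{x+1}-a\le J)+O(N^{-b}).
\end{equation}

Run the exploration with $u_1=0$, $a_1=0$, $u_2=(x+1)e_2$ and $a_2=a+s(x+1)$. Then
\[
S:=\min_y\,\{\tau(\ell,y)-sy\}=\min\{F(0),F(u_2)+a\}=F(0)-(B_{x+1}-a)_+.
\]
Call a type-$2$ vertex $v$ \emph{blocked} if some type-$1$ vertex within distance $R$ of $v$ was settled before it, or if $\|v\|\le R$ and $\tau(v)\ge-2L$. This is known when $v$ is settled. An edge $e$ examined at a type-$1$ vertex is sent to $e$, unless that destination is taken. An edge $e$ examined at an unblocked type-$2$ vertex is sent to $e-e_2$. The latter destination is always free, since otherwise a type-$1$ vertex within distance $2$ would have been settled. Edges examined at blocked vertices get no destination. Stars denote quantities in the new environment, and we work on the event that Lemma~\ref{lem:basic} holds for both environments.

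We claim that every edge examined at a type-$1$ vertex $v$ is copied. If not, its destination was taken at an unblocked type-$2$ vertex $v'$, settled earlier, with $\|v-v'\|\le2$. Then $\tau(v')\le\tau(v)\le\tau(v')+2L$. Let $z$ be the first vertex of $\gamma(0,v)$ with $\tau(z)\ge\tau(v')$. The portion from $z$ to $v$ has passage time at most $2L$, and hence at most $CL$ edges. If $z\neq0$, the predecessor of $z$ is a type-$1$ vertex within distance $R$ of $v'$, settled before $v'$. If $z=0$, then $\|v'\|\le R$ and $\tau(v')\ge\tau(v)-2L\ge-2L$. In both cases $v'$ is blocked, a contradiction.

It follows that $T^*(0,z)\le T(0,z)$ for every type-$1$ vertex $z$. Consequently, each blocked vertex $v$ has within distance $R$ a vertex $z$, either of type $1$ or equal to $0$, with
\begin{equation}\label{eq:witness}
T^*(0,z)\le T(0,z)\le\tau(v)+2L.
\end{equation}

We compare $S$ with $S^*:=\min\{F^*(0),F^*(xe_2)+a\}$. Let $\pi$ be the path attaining $S$. If $\pi$ has type $1$, or has type $2$ and contains no blocked vertex, then it is copied in full and $S^*\le S$. Otherwise let $v$ be its last blocked vertex and take $z$ as in \eqref{eq:witness}. In the new environment, go from $0$ to $z$, use at most $R+2$ edges to reach the copy of the part of $\pi$ after $v$, and follow that copy. (If $v$ is the endpoint of $\pi$, go from $z$ to $v$.) This gives $S^*\le S+J$. The same detour in the original environment gives $F(0)\le S+J$, so that $0\le B_{x+1}-a\le J$. Thus, w.o.p.,
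\[
S^*\le S+J\cdot\mathbf 1\{0\le B_{x+1}-a\le J\}.
\]
Taking expectations and using Lemma~\ref{lem:copy} proves \eqref{eq:heat}.

Let $M_k(x):=\EE(B_x)_+^k$ for even $k\ge2$, and let $M_0:=1$. Since $|B_x|\le(L+\mu_0)x$ w.o.p., multiplying \eqref{eq:heat} by $k(k-1)a^{k-2}$ and integrating over $a$ gives
\[
M_k(x+1)\le M_k(x)+k(k-1)J^2M_{k-2}(x+1)+1.
\]
As $B_0=0$, induction on $k$ yields $M_k(x)\le C_k(J^2x)^{k/2}$. The reflection exchanging $0$ and $xe_2$ replaces $s$ by $-s$ and gives the same bound for $(B_x)_-$. Markov's inequality completes the proof.
\end{proof}

\section{From diffusive increments to the geometry of geodesics}\label{sec:geometry}

\subsection{Passage times to a line}
For $|s|<\mu_0$ let $\Delta_s(\eta):=2H(s)-H(s+\eta)-H(s-\eta)\ge0$, and define
\[
\eta_\ell(s):=\max\Big\{\eta\le\tfrac12(\mu_0-|s|):\ \ell\,\eta\,\Delta_s(\eta)\le1\Big\},\qquad\sigma_\ell(s):=\frac1{\eta_\ell(s)}.
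\]
We have $\Delta_s(\eta)=\int(\eta-|t-s|)_+\,\nu(dt)$ for the positive measure $\nu=-H''$. Hence $\Delta_{s'}(\eta-|s-s'|)\le\Delta_s(\eta)$, and $\Delta_s(\eta)/\eta$ is non-decreasing. Therefore
\begin{equation}\label{eq:sigma}
\eta_\ell\text{ is $1$-Lipschitz},\qquad c\le\sigma_\ell(s)\le\sigma_{M\ell}(s)\le\sqrt M\sigma_\ell(s)\quad\text{for }M\ge1.
\end{equation}

\begin{prop}\label{prop:line}
Let $\ell\ge1$ and $|s|\le s_0$, and let $\theta$ attain the minimum defining $H(s)$. Then
\[
F_\ell^s(0)-\ell H(s)\prec\sigma_\ell(s),
\]
and every vertex $(t,y)$ of the optimal path satisfies $y-t\theta\prec\sigma_\ell(s)^2$.
\end{prop}

\begin{proof}
Suppose that for some $0\le\alpha\le1/2$ we know $F^s_\ell-\ell H(s)\prec\ell^\alpha\sigma_\ell(s)$, for all $s_0$ and $A$. By \eqref{eq:crude} this holds with $\alpha=1/2$. We show that it then holds with $\alpha/2$. Iterating proves the first assertion, and the second is \eqref{eq:band} below with $\alpha=0$. In view of \eqref{eq:crude} we may assume that $\ell$ exceeds a small power of $N$. Write $\sigma=\sigma_\ell(s)$.

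\emph{Confinement.} Let $v=(t,y)$ lie on the optimal path. By \eqref{eq:crude}, $|t|\le2\ell$ w.o.p. For $s'=s\pm1/(2\sigma)$ we have $\sigma_\ell(s')\le2\sigma$ by \eqref{eq:sigma}. Since $H>0$,
\begin{align*}
F_\ell^s(0)=T(0,v)-sy+F^s_{\ell-t}(v)&\ge F_t^{s'}(0)+(s'-s)y+F^s_{\ell-t}(v)\\
&\ge tH(s')+(s'-s)y+(\ell-t)H(s)-\Op(\ell^\alpha\sigma).
\end{align*}
For the two values of $s'$, the numbers $H(s)-(s'-s)\theta-H(s')$ are non-negative, and their sum is $\Delta_s(1/(2\sigma))\le\sigma/\ell$. Hence $(s'-s)(y-t\theta)\le\Op(\ell^\alpha\sigma)$ for both, that is,
\begin{equation}\label{eq:band}
y-t\theta\prec\ell^\alpha\sigma^2.
\end{equation}

\emph{Concentration.} Let $R:=\lceil N^\ep\ell^\alpha\sigma^2\rceil$. W.o.p., $F_\ell^s(0)$ is unchanged if paths are restricted to the band $\{|t|\le2\ell,\ |y-t\theta|\le R\}$. The translate of this band by $3Re_2$ is disjoint from it. So $F^s_\ell(0)$ and $F^s_\ell(3Re_2)$ agree w.o.p.\ with two independent, identically distributed variables. By Proposition~\ref{prop:upper} their difference is $\Op(\sqrt R)$. By symmetrization each is within $\Op(\sqrt R)$ of its median. As $\ep$ is arbitrary,
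\begin{equation}\label{eq:conc}
F^s_\ell(0)-\EE F_\ell^s(0)\prec\ell^{\alpha/2}\sigma.
\end{equation}

\emph{The mean.} Let $a(\ell):=\EE F^s_\ell(0)-\ell H(s)$. Every path to column $2\ell$ meets column $\ell$, so
\[
F^s_{2\ell}(0)=\min_y\,\{T(0,(\ell,y))-sy+F^s_\ell((\ell,y))\}.
\]
Thus w.o.p.\ $F^s_{2\ell}(0)-F^s_\ell(0)$ lies between the least and the greatest of polynomially many variables distributed as $F_\ell^s(0)$. Applying \eqref{eq:conc} with $N=\ell$ gives $|a(2\ell)-2a(\ell)|\le C\ell^{\alpha/2+\ep}\sigma_\ell(s)$ for all $\ell$. Since $a(\ell)/\ell\to0$, \eqref{eq:sigma} gives, for $\ep<1/4$,
\[
|a(\ell)|\le C\sum_{k\ge0}2^{-k}(2^k\ell)^{\alpha/2+\ep}\,2^{k/2}\sigma\le C\ell^{\alpha/2+\ep}\sigma.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:corner}
For every $\ep>0$ we have $\sigma_\ell(s)\ge c\ell^{1/4-\ep}$ for all $\ell\ge1$ and $|s|\le s_0$. Consequently $m$ is continuously differentiable, and $m'(\theta_1)<\mu_0$ for some $\theta_1>1$.
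\end{lem}

\begin{proof}
We use the following consequence of the perturbation lemma of \cite[Section 2.3]{DEP}. There are $\delta>0$ and a Borel set $B$ with $G(B)\ge0.999$ with this property. For every $\lambda\in[0,1]$ there is an increasing map $g$, defined $G$-almost everywhere, such that $g(t)\ge t+\delta\lambda\mathbf 1_B(t)$ and
\[
G^k(g(E))\ge e^{-k\lambda^2}G^k(E)^2\qquad\text{for all $k$ and all Borel }E\subset\RR^k,
\]
where $g$ acts on each coordinate.

Take $N=\ell$ large, $\sigma=\sigma_\ell(s)$ and $R=\ell^\ep\sigma^2$. Let $F^\circ$ be $F^s_\ell(0)$ with paths restricted to the band $\{|t|\le2\ell,\ |y-t\theta|\le R\}$, which has $k\le C\ell R$ edges. By Proposition~\ref{prop:line}, $|F^\circ-\ell H(s)|\le\ell^\ep\sigma$ w.o.p. Let $E$ be the event that $F^\circ\ge\ell H(s)-\ell^\ep\sigma$ and that every self-avoiding path of $\ell$ edges from $0$ in the band has at least half of its weights in $B$. A union bound gives $\PP(E)\ge1/2$. With $\lambda=k^{-1/2}$, the event $g(E)$ has probability at least $1/(4e)$, and on it $F^\circ\ge\ell H(s)-\ell^\ep\sigma+\delta\lambda\ell/2$. Hence $\delta\lambda\ell\le4\ell^\ep\sigma$, which gives $\sigma^4\ge c\ell^{1-3\ep}$.

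If $m$ had a corner, then $H$ would be affine on an interval, at whose midpoint $\sigma_\ell$ would be bounded. So $m$ is differentiable, and $m'$ is continuous by convexity. Symmetry in the diagonal gives $m'(1)=m(1)/2\le\mu_0$. Equality would force $m(\theta)=\mu_0(1+|\theta|)$ on $[-1,1]$, which has a corner. So $m'(1)<\mu_0$, and the last assertion follows by continuity.
\end{proof}

Being bounded, monotone and continuous, $m'$ is uniformly continuous. Hence for every $\zeta>0$ there is $c>0$ such that for $|s|\le s_0$,
\begin{equation}\label{eq:breg}
|m'(\theta)-s|\ge\zeta\quad\Longrightarrow\quad m(\theta)-s\theta-H(s)\ge c(1+|\theta|).
\end{equation}

Let $Q_\ell(u,y)$ be the passage time from $(0,u)$ to $(\ell,y)$ within the slab $[0,\ell]$. Put
\[
\widetilde F^s_\ell(u):=\min_y\,\{Q_\ell(u,y)-s(y-u)\},
\]
and let $Y^s(u)$ be the minimizing $y$. It is non-decreasing in $s$.

\begin{lem}\label{lem:slab}
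We have $0\le\widetilde F^s_\ell(0)-F^s_\ell(0)\prec1$. In particular, $\widetilde F^s_\ell(0)-\widetilde F^s_\ell(x)\prec\sqrt{|x|}$ and $\widetilde F^s_\ell(0)-\ell H(s)\prec\sigma_\ell(s)$.
\end{lem}

\begin{proof}
Let $z$ be the first visit of the optimal path for $F^s_\ell(0)$ to column $\ell$, and let $(0,y)$ be its last visit to column $0$ before $z$. By Lemma~\ref{lem:basic} and Proposition~\ref{prop:upper},
\[
\mu_0|y|-\Op(\sqrt{|y|})\le T(0,(0,y))=sy+F^s_\ell(0)-F^s_\ell((0,y))\le sy+\Op(\sqrt{|y|}).
\]
So $y\prec1$. Replace the portion before $(0,y)$ by a vertical segment and delete the portion after $z$. The result lies in the slab. Since $F^s_0(z)\prec1$, its value is at most $F^s_\ell(0)+\Op(1)$.
\end{proof}

\subsection{The scale $w$}
Call $v=(\ell,h)$ \emph{admissible} if $\ell\ge N^{c_0}$ and $|m'(h/\ell)|\le s_0$. Like $s_0$, the constant $c_0>0$ is fixed but arbitrary. We define $\cC$ using the $\theta_1$ of Lemma~\ref{lem:corner}, so that its long vectors are admissible for a suitable $s_0$. Admissible vectors satisfy $|h|\le C\ell$ and $w(v)\le C\ell$.

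As for $\Delta_s$, convexity gives $\Psi(v+de_2,x-|d|)\le\Psi(v,x)$ for $|d|\le x$. Together with the monotonicity of $\Psi(v,x)/x$ and homogeneity, this yields
\begin{equation}\label{eq:wcomp}
\begin{gathered}
w(v+de_2)\ge\tfrac14w(v)\ \text{ if }|d|\le\tfrac12w(v),\qquad w(v+de_2)\le4w(v)+2|d|\ \text{ for all }d,\\
\lambda w(v)\le w(\lambda v)\le w(v)\ \text{ for }0<\lambda\le1.
\end{gathered}
\end{equation}

For admissible $v=(\ell,h)$ and $w=w(v)$ define
\[
\rho=\rho(v):=\frac{\mu(v+we_2)-\mu(v-we_2)}{2w},\qquad\Gamma(s):=\mu(v)-sh-\ell H(s)\ge0.
\]

\begin{lem}\label{lem:w}
Let $v=(\ell,h)$ be admissible, let $\ep>0$ and let $N$ be large.
\begin{enumerate}
\item $|m'((h+d)/\ell)-\rho|\le2/\sqrt w$ for $|d|\le w/2$.
\item $\Gamma(s)\ge|s-\rho|w-\sqrt w/2$ for all $s$, and $\Gamma(s)\le\sqrt w$ if $|s-\rho|\le1/(2\sqrt w)$.
\item $\sigma_\ell(s)\le4\sqrt w$ if $|s-\rho|\le1/(4\sqrt w)$.
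\item $w\ge c\ell^{1/2-\ep}$.
\end{enumerate}
\end{lem}

\begin{proof}
The convex function $g(d):=\mu(v+de_2)-\mu(v)-\rho d$ has $g(0)=0$ and $g(\pm w)=\sqrt w/2$. Therefore $g(d)\ge-|d|/(2\sqrt w)$ for $|d|\le w$, and $g(d)\ge|d|/(2\sqrt w)$ for $|d|\ge w$. Comparing $g(\pm w/2)$ with $g(\pm w)$ gives (1). Item (2) follows since $\Gamma(s)=\max_d\{(s-\rho)d-g(d)\}$.

Next, $w^{-1/2}=\Psi(v,w)/w\le m'((h+w)/\ell)-m'((h-w)/\ell)$. By uniform continuity, $w\to\infty$ uniformly as $\ell\to\infty$, and so $|\rho|\le s_0+o(1)$. For $\eta=1/(2\sqrt w)$ we have
\[
\ell\Delta_\rho(\eta)=\Gamma(\rho+\eta)+\Gamma(\rho-\eta)-2\Gamma(\rho)\le2\sqrt w.
\]
Hence $\eta_\ell(\rho)\ge\eta$. Now \eqref{eq:sigma} gives (3), and Lemma~\ref{lem:corner} gives (4).
\end{proof}

\subsection{Passage times between points}
We transfer the estimates for lines to points by crossing paths. In this subsection $v=(\ell,h)\in\ZZ^2$ is admissible, $w=w(v)$, $\rho=\rho(v)$ and $Q=Q_\ell$.

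\begin{lem}\label{lem:bracket}
Let $\ep>0$ be small and $\rho_\pm:=\rho\pm N^\ep/\sqrt w$. W.o.p., $Y^{\rho_+}(0)\ge h+w/2$ and $Y^{\rho_-}(0)\le h-w/2$.
\end{lem}

\begin{proof}
We prove the first inequality; the second is symmetric. Put $\lambda:=N^\ep$ and
\[
\varphi(s):=\Gamma(s)-\Gamma(\rho)-(s-\rho)w/2=\ell H(\rho)-\ell H(s)-(s-\rho)(h+w/2).
\]
This function is convex and vanishes at $\rho$. By Lemma~\ref{lem:w}, it is at least $\lambda\sqrt w/5$ on the interval $I:=[\frac12(\rho+\rho_+),\rho_+]$.

We claim that some $s\in I$ has $\sigma_\ell(s)\le\lambda^{-1/2}\varphi(s)$. Suppose not. Then every $s\in I$ has $\eta:=\eta_\ell(s)\le5(\lambda w)^{-1/2}$, which is small enough to force $\ell\eta\Delta_s(\eta)=1$. As $\varphi(s-\eta)\le\varphi(s)$,
\[
\varphi(s+\eta)-\varphi(s)\ge\ell\Delta_s(\eta)=\sigma_\ell(s)>\lambda^{-1/2}\varphi(s).
\]
Crossing $I$ takes at least $\lambda^{3/2}/10$ steps $s\mapsto s+\eta_\ell(s)$, in which $\varphi$ grows by a factor $e^{c\lambda}$. This is impossible, as $\varphi\le C\ell$.

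Fix such an $s$. If $Y^s(0)<h+w/2$, then $\widetilde F^s_\ell(0)\ge\widetilde F^\rho_\ell(0)-(s-\rho)(h+w/2)$. By Lemma~\ref{lem:slab} this implies, w.o.p., that $\varphi(s)\le\lambda^{1/4}(\sigma_\ell(s)+\sigma_\ell(\rho))$, which is false. So $Y^{\rho_+}(0)\ge Y^s(0)\ge h+w/2$ w.o.p.
\end{proof}

\begin{lem}\label{lem:cross}
Let $(u,y)$ and $(u',y')$ be pairs of integers which agree in one coordinate. Put $d:=y-u$ and $d':=y'-u'$, and suppose that $|d-h|\le w/2$. For every small $\ep>0$, w.o.p.,
\[
Q(u,y)-Q(u',y')\le\rho(d-d')+N^\ep\frac{|d-d'|}{\sqrt w}+Z,
\]
where $Z$ is a random variable with $\EE Z=0$ and $Z\prec\sqrt{|d-d'|}$.
\end{lem}

\begin{proof}
By the half-turn symmetry of the slab we may assume $y=y'$. Let $s=\rho_+$ if $u'>u$ and $s=\rho_-$ if $u'<u$, and put $Y:=Y^s(u)$. By Lemma~\ref{lem:bracket}, w.o.p.\ $Y\ge y$ in the first case and $Y\le y$ in the second. The slab geodesics from $u$ to $Y$ and from $u'$ to $y$ then intersect, and exchanging their final portions gives $Q(u,y)+Q(u',Y)\le Q(u,Y)+Q(u',y)$. Hence
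\[
Q(u,y)-Q(u',y)\le Q(u,Y)-Q(u',Y)\le s(u'-u)+\widetilde F^s_\ell(u)-\widetilde F^s_\ell(u').
\]
Take $Z:=\widetilde F^s_\ell(u)-\widetilde F^s_\ell(u')$ and apply Lemma~\ref{lem:slab}.
\end{proof}

Write $q_\ell(d):=\EE Q_\ell(0,d)$. Taking expectations in Lemma~\ref{lem:cross} gives
\begin{equation}\label{eq:meanslope}
q_\ell(d)-q_\ell(d')-\rho(d-d')\prec\frac{|d-d'|}{\sqrt w}\qquad\text{if }|d-h|,\,|d'-h|\le w/2.
\end{equation}

\begin{prop}\label{prop:point}
Let $\pi$ be the geodesic of the slab $[0,\ell]$ from $0$ to $v$. The following hold w.o.p.
\begin{enumerate}
\item $Q(0,h)-\mu(v)\prec\sqrt w$.
\item Every vertex $(t,y)$ of $\pi$ satisfies $y-th/\ell\prec w$.
\item If $z\in\pi$, then each of $z$ and $v-z$ is admissible, for a slightly larger $s_0$ and a smaller $c_0$, provided that its first coordinate is at least $\ell^{2/3}$.
\item Between its first and last visits to any column, $\pi$ has $\Op(1)$ edges.
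\item $\gamma(0,v)$ consists of a slab geodesic from column $0$ to column $\ell$ and two end pieces with $\Op(1)$ edges. In particular $Q(0,h)-T(0,v)\prec1$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The lower bound follows from $Q(0,h)\ge\widetilde F^\rho_\ell(0)+\rho h$ and Lemmas~\ref{lem:slab} and~\ref{lem:w}. For the upper bound let $Y:=Y^\rho(0)$ and $s:=\rho\pm1/(4\sqrt w)$. From $\widetilde F^s_\ell(0)\le\widetilde F^\rho_\ell(0)-(s-\rho)Y$ we get
\[
(s-\rho)(Y-h)\le\Gamma(s)-\Gamma(\rho)+\Op(\sqrt w)=\Op(\sqrt w).
\]
So $Y-h\prec w$, and Lemma~\ref{lem:cross} gives
\[
Q(0,h)\le Q(0,Y)+\rho(h-Y)+\Op(\sqrt w)=\widetilde F^\rho_\ell(0)+\rho h+\Op(\sqrt w)=\mu(v)+\Op(\sqrt w).
\]

(2) With the same two values of $s$, Proposition~\ref{prop:line} gives
\[
Q(0,h)\ge tH(s)+sy+(\ell-t)H(\rho)+\rho(h-y)-\Op(\sqrt w).
\]
Comparing with (1), we find $(s-\rho)(y-th/\ell)\le\frac t\ell(\Gamma(s)-\Gamma(\rho))+\Op(\sqrt w)$, which proves (2).

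(3) Let $s:=m'(h/\ell)$ and $f(t,y):=\mu(t,y)-sy-tH(s)\ge0$. Then $f(v)=0$, so (1) and Lemma~\ref{lem:basic} give $f(z)+f(v-z)\prec\sqrt\ell$. Now apply \eqref{eq:breg}.

(4) By symmetry consider a column $k\le\ell/2$. Let $z,z'$ be the first and last visits, and put $d:=\|z-z'\|$. After $z'$, the path is a geodesic of the slab $[k,\ell]$. We may compare $\pi$ with the path which follows $\pi$ to $z$ and then takes the geodesic of that slab from $z$. By (3), Lemma~\ref{lem:cross} applies to $v-z$. So the passage time $t_0$ of $\pi$ between $z$ and $z'$ satisfies
\[
\mu_0d-\Op(\sqrt d)\le t_0\le s_1d+\Op(\sqrt d)
\]
for a constant $s_1<\mu_0$. Hence $d\prec1$ and $t_0\prec1$, and Lemma~\ref{lem:basic} bounds the number of edges.

(5) Let $(\ell,y)$ be the first visit of $\gamma(0,v)$ to column $\ell$, and let $(0,u)$ be its last earlier visit to column $0$. Put $d:=|u|+|y-h|$. The total passage time $t_0$ of the two end pieces satisfies
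\[
\mu_0d-\Op(\sqrt d)\le t_0=T(0,v)-Q(u,y)\le Q(0,h)-Q(u,y).
\]
Since $Q(u,y)\ge\widetilde F^\rho_\ell(u)+\rho(y-u)$, the right-hand side is at most $|\rho|d+\Op(\sqrt w)$. So $d\prec\sqrt w$, and in particular $d\le w/2$. Two applications of Lemma~\ref{lem:cross} now bound the right-hand side by $|\rho|d+\Op(\sqrt d)$. We conclude as in (4).
\end{proof}

By (4) and (5), w.o.p.\ $\gamma(0,v)$ has $\Op(1)$ vertices in each column, and $\Op(k+1)$ edges before its last visit to column $k$.

\begin{cor}\label{cor:holder}
Let $\bar Q:=Q-\EE Q$. If $(\ell,y-u)$ and $(\ell,y'-u')$ are admissible, then
\[
\bar Q(u,y)-\bar Q(u',y')\prec\sqrt{|u-u'|+|y-y'|}.
\]
\end{cor}

\begin{proof}
Let $d:=|u-u'|+|y-y'|$. If one of the two vectors has $w\ge2d$, apply Lemma~\ref{lem:cross} at that vector, in both directions and to one coordinate at a time. Then $Q(u,y)-Q(u',y')$ is within $\Op(\sqrt d)$ of a constant. Otherwise both $\bar Q(u,y)$ and $\bar Q(u',y')$ are $\Op(\sqrt d)$ by Proposition~\ref{prop:point}.
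\end{proof}

\section{Proof of the disjoint geodesics proposition}\label{sec:disjoint}

\subsection{Pulling two clusters apart}
We prove the diffusive lower bound for a target which forces nearby optimal paths to merge. Let $N^{c_0}\le X\le N$ and $N^{10}\le D\le3N^{10}$ be integers, and let $|s|\le s_0$. Independently of everything else, mark each vertex of column $D$ as an \emph{exit} with probability $1/(8X)$. Define
\[
V_D(u):=\min\{Q_D(u,y)-s(y-u):\ (D,y)\text{ is an exit}\},
\]
and let $Y(u)$ be the minimizing $y$.

Every vertex of column $D$ has an exit within distance $\Op(X)$. So Proposition~\ref{prop:point} and \eqref{eq:crude} give
\begin{equation}\label{eq:V}
V_D(u)-DH(s)\prec\sqrt D.
\end{equation}
By \eqref{eq:breg}, the displacement of the optimal path is admissible w.o.p., so Proposition~\ref{prop:point}(4) applies to this path.

Two optimal paths which meet end at the same exit, so $Y$ is non-decreasing. Let each $u$ with $Y(u)\ne Y(u+1)$ send unit mass to $Y(u)$. Each exit receives mass at most one. By the mass transport principle, $\PP(Y(0)\ne Y(1))\le1/(8X)$, and hence
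\begin{equation}\label{eq:merge}
\PP(Y(0)=Y(x))\ge7/8\qquad\text{for }0\le x\le X.
\end{equation}

\begin{prop}\label{prop:lower}
For every $\ep>0$ and all large $N$, we have $\EE|V_D(0)-V_D(X)|\ge N^{-\ep}\sqrt X$.
\end{prop}

\begin{proof}
Let $f$ be the density of $G$. By continuity of translations in $L^1$ we can fix $0<\xi\le1$ such that
\[
\mathcal G:=\{t:\ f(t-\xi)\ge f(t)/2>0\}\quad\text{satisfies}\quad G(\mathcal G)\ge0.99.
\]
We may assume that $\ep$ is small. Put $k:=\lceil\log^2N\rceil$, $K:=\lceil N^\ep\rceil$ and $B_x:=V_D(0)-V_D(x)$. We show that for $X/2\le x\le X-K$ and $|a|\le10\sqrt X$,
\begin{equation}\label{eq:reverse}
\EE(B_{x+K}-a)_+-\EE(B_x-a)_+\ge\frac{\xi}{8k}\,\PP\big(|B_{x+K}-a|\le\tfrac\xi2,\ Y(0)=Y(x+K)\big)-N^{-10}.
\end{equation}

\emph{The new environment.} Run the exploration inside the slab $[0,D]$, with $u_1=0$, $a_1=0$, $u_2=xe_2$ and $a_2=a+sx$. An edge $e$ examined at a type-$1$ vertex is sent to $e$, and one examined at a type-$2$ vertex is sent to $e+Ke_2$. There is one exception: no destination is given if the other type has already used a destination within distance $3k$ of the proposed one. Exit marks are treated as the weights of pendant edges at the vertices of column $D$, and are copied by the same rule. The proof of Lemma~\ref{lem:copy} shows that the new weights and marks have the original law. Let
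\[
S:=\min\{V_D(0),V_D(x)+a\},\qquad S^*:=\min\{V^*_D(0),V^*_D(x+K)+a\}.
\]
The left-hand side of \eqref{eq:reverse} equals $\EE(S-S^*)$.

\emph{The winning path is copied.} Let $\pi$ attain $S$, and suppose that it has type $1$; the other case is symmetric. By Proposition~\ref{prop:point}(4), w.o.p.\ the height of $\pi$ varies by at most $K/4$ over any $10k$ consecutive columns. Suppose that a type-$2$ vertex $z$ has $z+Ke_2$ within distance $3k+2$ of $\pi$. Then the downward vertical ray from $z$ avoids $\pi$. So do the upward vertical ray from $u_2$ and the type-$2$ path from $u_2$ to $z$. Together these separate the two sides of the slab, which $\pi$ joins, a contradiction. Hence all the edges of $\pi$ and its exit mark are copied, and $S^*\le S$ w.o.p.

\emph{The edges at the sources are copied.} W.o.p., $\tau_2\ge(\mu_0-|s|)x-o(x)>a_1$ at all vertices within distance $2K$ of $u_1$, and $\tau_1\ge\mu_0x-o(x)>a_2$ at all vertices within distance $2K$ of $u_2$. So each $u_i$ has type $i$ and is settled before the other type comes within distance $2K$. In the new environment, the edges at $0$ are therefore type-$1$ copies and those at $(x+K)e_2$ are type-$2$ copies.

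\emph{Near ties produce a gain.} Let $\pi_1,\pi_2$ be the optimal paths for $V_D^*(0)$ and $V_D^*(x+K)$. Let $\mathcal A$ be the event that they have the same exit, that $|B^*_{x+K}-a|\le\xi/2$, that the conclusions of the last two paragraphs hold, and that any $k$ consecutive edges of $\pi_1$ or $\pi_2$ include one with weight in $\mathcal G$. The last condition holds w.o.p., by a union bound over self-avoiding paths.

On $\mathcal A$, follow $\pi_1$ until it meets $\pi_2$, and then follow $\pi_2$ backwards. This path begins with a type-$1$ copy and ends with a type-$2$ copy. Copies of different types are at distance at least $3k$, so it contains $3k$ consecutive fresh edges. Thus some $\pi_i$ contains $k$ consecutive fresh edges, and in the first such run the $j$th edge has weight in $\mathcal G$ for some $j\le k$. Split $\mathcal A$ into $2k$ events $\mathcal A_{ij}$ accordingly. On $\mathcal A_{ij}$, lower the weight of that edge by $\xi$.

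This operation changes neither the original environment, nor $S$, nor the set of fresh edges. The path $\pi_i$ remains optimal for its source. So the modified edge can be identified from the outcome, and the operation is injective on $\mathcal A_{ij}$. Given the original environment the fresh weights are IID, so by the definition of $\mathcal G$ the image has probability at least $\PP(\mathcal A_{ij})/2$. Before the operation, the value of $\pi_i$ in the minimum defining $S^*$ was at most $S^*+\xi/2\le S+\xi/2$. After it, $S^*\le S-\xi/2$. Hence $\PP(S-S^*\ge\xi/2)\ge\PP(\mathcal A)/(4k)$. Since $S\ge S^*$ w.o.p., \eqref{eq:reverse} follows.

\emph{Summation.} Let $\beta:=\EE|B_X|$; we may assume $\beta\le\sqrt X$. Consider the values $x=X-K,X-2K,\dots$ which are at least $X/2$. There are at least $X/(3K)$ of them. Each $B_x$ has mean zero, so \eqref{eq:reverse} with $a=0$ gives $\EE|B_{x+K}|\le\beta+1$. By Markov's inequality and \eqref{eq:merge}, the integral over $|a|\le4\beta+5$ of the probability in \eqref{eq:reverse} is at least $\xi/2$. On the other hand, by Jensen's inequality, the left-hand sides of \eqref{eq:reverse} sum to at most $\EE(B_X-a)_+-(-a)_+\le\beta/2$. Summing over $x$ and integrating over $a$, we obtain
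\[
\frac X{3K}\cdot\frac{\xi^2}{16k}\le(4\beta+5)\beta+1,
\]
which proves the proposition.
\end{proof}

\subsection{The mean exceeds the time constant}

\begin{lem}\label{lem:excess}
Let $v=(\ell,h)\in\ZZ^2$ be admissible with $\ell\le N$, and let $\delta>0$. For large $N$,
\[
q_\ell(h)-\mu(v)\ge N^{-\delta}\sqrt{w(v)}.
\]
\end{lem}

\begin{proof}
We may assume that $\delta$ is small. Let $w=w(v)$, $X:=\lfloor N^{-\delta}w\rfloor$ and $s:=m'(h/\ell)$, so that $\ell H(s)=\mu(v)-sh$. Write $a(D):=\EE V_D(0)$. Some $D\in[N^{10},2N^{10}]$ satisfies
\[
a(D+\ell+1)-a(D)\ge(\ell+1)H(s)-1.
\]
Indeed, otherwise summing $cN^9$ consecutive increments would contradict \eqref{eq:V}.

Let $V'$ be the analogue of $V_D$ for the slab $[\ell+1,\ell+1+D]$, and let $y\in\{h,h+X\}$ minimize $V'(y)$. Then $y$ is independent of the weights to the left of that slab, and by Proposition~\ref{prop:lower},
\[
\EE V'(y)=a(D)-\tfrac12\EE|V_D(0)-V_D(X)|\le a(D)-\tfrac12N^{-\delta/10}\sqrt X.
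\]
Bound $V_{D+\ell+1}(0)$ using the path which goes from $0$ to $(\ell,y)$ in the slab $[0,\ell]$, takes one horizontal step, and continues optimally. This gives
\[
(\ell+1)H(s)-1\le\max_{d\in\{h,h+X\}}\{q_\ell(d)-sd\}+\EE t_e-\tfrac12N^{-\delta/10}\sqrt X.
\]
By \eqref{eq:meanslope} and Lemma~\ref{lem:w}, the maximum equals $q_\ell(h)-sh+\Op(X/\sqrt w)$. Therefore
\[
q_\ell(h)-\mu(v)\ge\tfrac13N^{-3\delta/5}\sqrt w-\Op(N^{-\delta}\sqrt w)-C,
\]
and the lemma follows.
\end{proof}

\subsection{Counting fast crossings}
We now prove Proposition~\ref{prop:disjoint}. The proof applies to every admissible $v=(n,h)\in\ZZ^2$, and we will use it in this generality. Take $N=n$, and write $\theta:=h/n$ and $w:=w(v)$. Set
\[
M:=\lfloor n^\delta\rfloor,\qquad\ell:=\lfloor n/M\rfloor,\qquad h':=\lfloor\ell\theta\rfloor,\qquad w':=w(\ell,h'),\qquad\beta:=n^{-\delta/10}\sqrt{w'}.
\]
By \eqref{eq:wcomp}, $w/(8M)\le w'\le4w$.

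\subsubsection{The excess of a path}
Crossing paths gives $Q_\ell(0,d)+Q_\ell(1,d+1)\le Q_\ell(0,d+1)+Q_\ell(1,d)$, so $q_\ell$ is convex on $\ZZ$. Let $\kappa:=q_\ell(h'+1)-q_\ell(h')$. By \eqref{eq:meanslope} and Lemma~\ref{lem:w}, $\kappa-m'(\theta)\prec1/\sqrt{w'}$. For a path $\pi$ with displacement $(t,d)$ define
\[
\cE(\pi):=T(\pi)-tm(\theta)-\kappa(d-t\theta).
\]
This quantity is additive under concatenation. By the convexity of $q_\ell$ and Lemma~\ref{lem:excess}, for \emph{every} $d\in\ZZ$,
\begin{equation}\label{eq:meanexcess}
q_\ell(d)-\ell m(\theta)-\kappa(d-\ell\theta)\ge q_\ell(h')-\mu(\ell,h')-C\ge4\beta.
\end{equation}

\subsubsection{Every geodesic has a fast crossing}
Let $\pi$ be a slab geodesic as in the proposition. Its displacement $(n,d)$ has $|d-h|\le x=n^{-\delta}w$. By Proposition~\ref{prop:point} and Lemma~\ref{lem:w},
\[
\cE(\pi)\prec\sqrt w+x/\sqrt{w'}\prec\sqrt w.
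\]
For $1\le i\le M$, let $\pi_i$ be the portion of $\pi$ which ends at the first visit to column $i\ell$ and starts at the last earlier visit to column $(i-1)\ell$. It lies in the $i$th \emph{block}, the slab $[(i-1)\ell,i\ell]$. The rest of $\pi$ consists of at most $M$ portions with both ends in one column, and one portion with horizontal displacement less than $M$. Since $|\kappa|$ is bounded away from $\mu_0$, Lemma~\ref{lem:basic} shows that their total excess is at least $-\Op(M)$. As $M\le\sqrt w$, we get $\sum_i\cE(\pi_i)\le\Op(\sqrt w)$. But $M\beta\ge n^{\delta/3}\sqrt w$. Hence w.o.p.\ every such $\pi$ has $\cE(\pi_i)<\beta$ for some $i$.

By Proposition~\ref{prop:point}, w.o.p.\ the endpoints of $\pi_i$ are within vertical distance $n^{\delta/10}w$ of the segment $[0,v]$. On each column $i\ell$, divide this range into intervals of length $n^{-\delta}w'$. The number of triples $(i,I,I')$, consisting of a block and one interval on each of its sides, is at most $CM(Mn^{11\delta/10})^2\le n^{6\delta}$.

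\subsubsection{Fast crossings are not certain}
Fix such a triple. Let $\mathcal F$ be the event that some path from $I$ to $I'$ inside the block has excess less than $\beta$. We claim that
\begin{equation}\label{eq:notcertain}
\PP(\mathcal F)\le1-n^{-\delta}.
\end{equation}

Fix $s_1\in(s_0,\mu_0)$. If all displacements $(\ell,d)$ from $I$ to $I'$ have $|m'(d/\ell)|>s_1$, then by \eqref{eq:breg} and Lemma~\ref{lem:basic}, w.o.p.\ all these paths have excess at least $c\ell$, and \eqref{eq:notcertain} holds. Otherwise all the displacements are admissible for a larger $s_0$, since the intervals have length $o(\ell)$.

In that case fix a point in each interval, and let $Z$ be the centered passage time between them in the block. By Proposition~\ref{prop:point} and \eqref{eq:wcomp}, $Z\le n^{\delta/10}\sqrt w$ w.o.p. Since $\EE Z=0$,
\[
\PP(Z\ge-\beta)\ge\frac{\beta}{3n^{\delta/10}\sqrt w}\ge2n^{-\delta}.
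\]
By Corollary~\ref{cor:holder}, all the centered passage times from $I$ to $I'$ are within $\Op(n^{-\delta/2}\sqrt{w'})$ of $Z$, and hence w.o.p.\ within $\beta$ of it. If this holds and $Z\ge-\beta$, then by \eqref{eq:meanexcess} every path from $I$ to $I'$ in the block has excess at least $2\beta$. This proves \eqref{eq:notcertain}.

\subsubsection{Conclusion}
The event $\mathcal F$ is decreasing in the weights and is certified by the weights on a single path. By the van den Berg--Kesten inequality~\cite{BK} (see~\cite{AGH} for general product measures), the probability that $j$ edge-disjoint paths certify it is at most $\PP(\mathcal F)^j$. For $j\ge n^{2\delta}$ this is at most $\exp(-n^\delta)$. So w.o.p.\ each triple has at most $n^{2\delta}$ disjoint fast crossings. Disjoint geodesics have disjoint fast crossings, so there are at most $n^{8\delta}$ of them. This proves Proposition~\ref{prop:disjoint}.\qed

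\section{Proof of the main theorems}\label{sec:main}

We use the usual ordering of slab geodesics. Extend each geodesic crossing a slab by horizontal rays from its endpoints, so that it has an upper and a lower side. If both endpoints of $\pi'$ are weakly above those of $\pi$, then $\pi'$ lies weakly above $\pi$, since an excursion below $\pi$ would contradict the uniqueness of geodesics. Consequently,
\begin{equation}\label{eq:order}
\begin{gathered}
\text{a vertex common to two such geodesics lies on every slab geodesic}\\
\text{whose endpoints lie between theirs,}
\end{gathered}
\end{equation}
provided that the endpoints of the two are in the same order on both sides.

\subsection{The midpoint problem}

\begin{lem}\label{lem:classes}
Let $v=(\ell,h)\in\ZZ^2$ be admissible. W.o.p., the integers $0\le j\le w(v)$ can be split into $\Op(1)$ classes so that, within each class, the geodesics $\gamma(je_2,v+je_2)$ have a common vertex.
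\end{lem}

\begin{proof}
Consider first the slab geodesics $g_j$ from $je_2$ to $v+je_2$. Let $j_1:=0$, and let $j_{i+1}$ be the least $j>j_i$ for which $g_j$ is disjoint from $g_{j_i}$. By \eqref{eq:order}, the $g_j$ with $j_i\le j<j_{i+1}$ have a common vertex, and the $g_{j_i}$ are pairwise disjoint. Cover $[0,w(v)]$ by intervals of length $\ell^{-\delta}w(v)$. By Proposition~\ref{prop:disjoint}, w.o.p.\ at most $2\ell^{9\delta}$ of the $j_i$ lie in $[0,w(v)]$. As $\delta$ is arbitrary, the claim holds for slab geodesics.

By Proposition~\ref{prop:point}(5), each $\gamma(je_2,v+je_2)$ contains the slab geodesic from $(0,j+u)$ to $(\ell,h+j+y)$ for some $u,y\prec1$. There are $\Op(1)$ pairs $(u,y)$, and $w(\ell,h+y-u)\ge w(v)/4$ by \eqref{eq:wcomp}. Apply the slab statement to each pair.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
The lower bound on $w$ is Lemma~\ref{lem:w}(4). Let $N:=\|v-u\|$ and $W:=\min\{w(z-u),w(v-z)\}$. If $z-u$ or $v-z$ has length less than $N^{\ep/2}$, then $W\le CN^{\ep/2}$ and the bound is trivial. So both vectors may be assumed admissible.

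Write $u_j,z_j,v_j$ for the translates of $u,z,v$ by $je_2$, and let
\[
\mathcal J:=\{0\le j\le W:\ z_j\in\gamma(u_j,v_j)\}.
\]
Apply Lemma~\ref{lem:classes} to the geodesics $\gamma(u_j,z_j)$ and to the geodesics $\gamma(z_j,v_j)$, and take the common refinement of the two partitions. It has $\Op(1)$ classes.

Let $j,k\in\mathcal J$ lie in one class, and let $a,b$ be the common vertices of its first and second parts. The geodesic $\gamma(u_j,v_j)$ visits $a,z_j,b$ in this order, and $\gamma(u_k,v_k)$ visits $a,z_k,b$ in this order. By uniqueness they coincide between $a$ and $b$. Hence $z_k\in\gamma(u_j,z_j)\cup\gamma(z_j,v_j)$. This set has $\Op(1)$ vertices in the column of $z$, so each class contains $\Op(1)$ elements of $\mathcal J$. By translation invariance,
\[
W\cdot\PP\big(z\in\gamma(u,v)\big)\le\EE|\mathcal J|\prec1.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:sum}
For all $n\ge1$ we have $\sum_{|h|\le n}w(n,h)^{-1}\le Cn^{1/3}$ and $\min_{|h|\le n}w(n,h)\le Cn^{2/3}$.
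\end{lem}

\begin{proof}
We may assume that $n$ is large. If $W\le w(n,h)<2W$, then by \eqref{eq:wdef}, $m'$ increases by at least $(2W)^{-1/2}$ over $[(h-2W)/n,(h+2W)/n]$. Each point lies in at most $4W+1$ of these intervals, and the total increase of $m'$ is $2\mu_0$. So there are at most $CW^{3/2}$ such $h$. Summing over dyadic $W\le n^{2/3}$, and bounding each remaining term by $n^{-2/3}$, gives the first claim.

Now let $W=o(n)$ be an integer with $w(n,h)\ge W$ for all $|h|\le n$. Then $\Psi((n,h),W)\le\sqrt W$. Summed over the multiples $h$ of $W$ in $[-n,n]$, the left-hand sides telescope to at least $2Wm'(1-W/n)\ge cW$, since $m'(1)=m(1)/2>0$. Hence $cW\le3n/\sqrt W$, which gives the second claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mid}]
Let $v=(n,h)$ with $n$ large, and let $z$ be a vertex within distance $1$ of $v/2$. Then $z,v-z\in\cC$, and $w(z),w(v-z)\ge cw(v)$ by \eqref{eq:wcomp}. So Theorem~\ref{thm:general} gives
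\[
p(n,h)\le\frac{Cn^\ep}{w(n,h)}.
\]
If $\theta$ satisfies \eqref{eq:curv}, then $w=w(n,\theta n)$ satisfies $\sqrt w\le Cw^2/n$, so $w\ge cn^{2/3}$. With \eqref{eq:wcomp} this proves (1). Item (2) follows from Lemma~\ref{lem:sum} and Lemma~\ref{lem:w}(4).
\end{proof}

\subsection{Coalescence}

\begin{proof}[Proof of Theorem~\ref{thm:coal}]
Take $N=n$ large and $w=w(v)$. It is enough to prove the theorem for small $\ep$, with a fixed multiple of $\ep$ in the exponents. In every case we may assume $r\le n^{-\ep/2}w$, as otherwise there is nothing to prove. In particular $r=o(n)$.

\emph{Trapping.} Let $g_j$ be the geodesic of the slab $[r,n-r]$ from $(r,j)$ to $(n-r,h+j)$, where we take $r$ to be an integer. By \eqref{eq:wcomp}, $w(n-2r,h)$ is comparable to $w$. Let $R:=\lceil n^\ep r\rceil$. By Proposition~\ref{prop:point}, w.o.p.\ every geodesic from $\Lambda_r$ to $v+\Lambda_r$ contains a geodesic of this slab whose endpoints lie between those of $g_{-R}$ and $g_R$. By \eqref{eq:order}, it contains every common vertex of $g_{-R}$ and $g_R$.

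\emph{Counting breaks.} Fix $n^{2/3}\le\ell\le n-2r$, and let $\alpha_j$ be the portion of $g_j$ up to its first visit to column $r+\ell$. This is a geodesic of the slab $[r,r+\ell]$, and w.o.p.\ its displacement is admissible. Suppose that $w_*$ is a deterministic number such that w.o.p.\ the value of $w(\cdot)$ at this displacement is at least $w_*$.

Call $j\in2R\ZZ$ a \emph{break} if $g_j$ and $g_{j+2R}$ have no common vertex in the slab $[r,r+\ell]$. By \eqref{eq:order}, the paths $\alpha_j$ corresponding to different breaks are disjoint. For $0\le j\le n$, their starting points and their endpoints lie w.o.p.\ in two intervals of length $Cn$. Divide both into pieces of length $n^{-\ep}w_*/4$. Disjoint crossings have the same order at both ends, so they use at most $Cn^{1+\ep}/w_*$ pairs of pieces. By Proposition~\ref{prop:disjoint} and \eqref{eq:wcomp}, w.o.p.\ each pair is used at most $n^{8\ep}$ times. So the expected number of breaks in $[0,n]$ is at most $Cn^{1+9\ep}/w_*$. By translation invariance,
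\begin{equation}\label{eq:break}
\PP\big(g_{-R}\text{ and }g_R\text{ have no common vertex in the slab }[r,r+\ell]\big)\le\frac{Cn^{10\ep}r}{w_*}.
\end{equation}

For $\ell=n-2r$, the displacement of $\alpha_j$ is $(n-2r,h+\Op(1))$ by Proposition~\ref{prop:point}(4). So we may take $w_*=cw$, which proves (1).

For (2) we may assume $r\le n^{2/3}$. Take $\ell:=\lfloor n^{1-\delta-\ep}\rfloor$, and use \eqref{eq:break} at both ends of the slab. If both common vertices exist, then all the geodesics in question coincide between them. Each has $\Op(\ell+r)$ other edges, so any two differ in at most $n^{1-\delta}$ edges. By Lemma~\ref{lem:w} we may always take $w_*=c\ell^{1/2-\ep}$, which gives the first bound.

Finally, let $\theta$ be curved. By Proposition~\ref{prop:point}(2), w.o.p.\ the displacement $(\ell,d)$ of $\alpha_j$ has $|d-\ell\theta|\le W:=n^{2/3+\ep}$. For $x\le W$, convexity and \eqref{eq:curv} give
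\[
\Psi((\ell,d),x)\le\frac xW\,\Psi((\ell,\ell\theta),2W)\le\frac{CxW}\ell.
\]
So we may take $w_*=c\ell^2/W^2\ge cn^{2/3-2\delta-4\ep}$, which gives the second bound.
\end{proof}

\subsection{Fluctuations}

\begin{proof}[Proof of Theorem~\ref{thm:fluct}]
Item (1) follows from parts (1), (2) and (5) of Proposition~\ref{prop:point}. The bound on the mean follows from Lemma~\ref{lem:excess} and Proposition~\ref{prop:point}(5). Lastly, there are at most $Cn^{-\ep}w$ vertices $z$ in column $\lfloor n/2\rfloor$ within distance $n^{-\ep}w$ of $[0,v]$. Each has $z,v-z\in\cC$ and, by \eqref{eq:wcomp}, $w(z),w(v-z)\ge cw$. By Theorem~\ref{thm:general}, each lies on $\gamma(0,v)$ with probability at most $Cn^{\ep/4}/w$. A union bound completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AH} D. Ahlberg and C. Hoffman. Random coalescing geodesics in first-passage percolation. arXiv:1609.02447.

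\bibitem{Al97} K. S. Alexander. Approximation of subadditive functions and convergence rates in limiting-shape results. \emph{Ann. Probab.} 25 (1997).

\bibitem{Al23} K. S. Alexander. Geodesics, bigeodesics, and coalescence in first passage percolation in general dimension. \emph{Electron. J. Probab.} 28 (2023).

\bibitem{AGH} R. Arratia, S. Garibaldi and A. W. Hales. The van den Berg--Kesten--Reimer operator and inequality for infinite spaces. \emph{Bernoulli} 24 (2018).

\bibitem{ADH} A. Auffinger, M. Damron and J. Hanson. \emph{50 years of first-passage percolation}. Amer. Math. Soc., 2017.

\bibitem{BHS} R. Basu, C. Hoffman and A. Sly. Nonexistence of bigeodesics in planar exponential last passage percolation. \emph{Comm. Math. Phys.} 389 (2022). arXiv:1811.04908.

\bibitem{BKS} I. Benjamini, G. Kalai and O. Schramm. First passage percolation has sublinear distance variance. \emph{Ann. Probab.} 31 (2003).

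\bibitem{BK} J. van den Berg and H. Kesten. Inequalities with applications to percolation and reliability. \emph{J. Appl. Probab.} 22 (1985).

\bibitem{CD} J. T. Cox and R. Durrett. Some limit theorems for percolation processes with necessary and sufficient conditions. \emph{Ann. Probab.} 9 (1981).

\bibitem{DH} M. Damron and J. Hanson. Bigeodesics in first-passage percolation. \emph{Comm. Math. Phys.} 349 (2017).

\bibitem{DEP} B. Dembin, D. Elboim and R. Peled. Coalescence of geodesics and the BKS midpoint problem in planar first-passage percolation. \emph{Geom. Funct. Anal.} 34 (2024). arXiv:2204.02332.

\bibitem{HP} O. H\"aggstr\"om and R. Pemantle. First passage percolation and a model for competing spatial growth. \emph{J. Appl. Probab.} 35 (1998).

\bibitem{HW} J. M. Hammersley and D. J. A. Welsh. First-passage percolation, subadditive processes, stochastic networks, and generalized renewal theory. In \emph{Bernoulli--Bayes--Laplace Anniversary Volume}, Springer, 1965.

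\bibitem{HHF} D. A. Huse, C. L. Henley and D. S. Fisher. Huse, Henley, and Fisher respond. \emph{Phys. Rev. Lett.} 55 (1985).

\bibitem{JRS} C. Janjigian, F. Rassoul-Agha and T. Sepp\"al\"ainen. Differentiability of the shape function in the planar corner growth model. arXiv:2611.33433.

\bibitem{Ke86} H. Kesten. Aspects of first passage percolation. In \emph{\'Ecole d'\'et\'e de probabilit\'es de Saint-Flour XIV}, Lecture Notes in Math. 1180, Springer, 1986.

\bibitem{Ke93} H. Kesten. On the speed of convergence in first-passage percolation. \emph{Ann. Appl. Probab.} 3 (1993).

\bibitem{Gr} \emph{KPZ and Edwards--Wilkinson scale fluctuation bounds for a generalized class of lattice growth models}. Preprint, arXiv:2612.24334.

\bibitem{Li} T. M. Liggett. \emph{Interacting particle systems}. Springer, 1985.

\bibitem{NP} C. M. Newman and M. S. T. Piza. Divergence of shape fluctuations in two dimensions. \emph{Ann. Probab.} 23 (1995).

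\bibitem{OA1} OpenAI. No bigeodesics in planar first-passage percolation. Preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem{OA2} OpenAI. Strict convexity and differentiability of the planar exponential first-passage limit shape. Preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem{WA} J. Wehr and M. Aizenman. Fluctuations of extensive functions of quenched random couplings. \emph{J. Stat. Phys.} 60 (1990).

\end{thebibliography}

\end{document}
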